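\documentclass[11pt,notitlepage]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathabx,enumitem,hyperref}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{eg}[df]{Example}
\newtheorem{rem}[df]{Remark}
\newtheorem{sett}[df]{Setting}
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{pp}[df]{Proposition}
\newtheorem{co}[df]{Corollary}
\newtheorem{lm}[df]{Lemma}
\newcommand{\Vbb}{\mathbb V}\newcommand{\Wbb}{\mathbb W}\newcommand{\Mbb}{\mathbb M}
\newcommand{\Xbb}{\mathbb X}\newcommand{\Ybb}{\mathbb Y}\newcommand{\Bbbb}{\mathbb B}
\newcommand{\Tbb}{\mathbb T}\newcommand{\Ebb}{\mathbb E}\newcommand{\Cbb}{\mathbb C}
\newcommand{\Nbb}{\mathbb N}\newcommand{\Zbb}{\mathbb Z}
\newcommand{\fx}{\mathfrak X}\newcommand{\fq}{\mathfrak Q}
\newcommand{\mc}{\mathcal}\newcommand{\fk}{\mathfrak}\newcommand{\MO}{\mathcal O}
\newcommand{\ST}{\mathscr T}\newcommand{\SV}{\mathscr V}
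\newcommand{\SX}{S_{\fx}}\newcommand{\DX}{D_{\fx}}
\newcommand{\bbs}{\boxbackslash}\newcommand{\blt}{\bullet}
\newcommand{\wtd}{\widetilde}\newcommand{\wht}{\widehat}\newcommand{\ovl}{\overline}
\newcommand{\idt}{\mathbf 1}\newcommand{\bk}[1]{\langle #1\rangle}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Specm}{Specm}\DeclareMathOperator{\Spec}{Spec}
\numberwithin{equation}{section}

\title{Conformal Blocks of Quasi-lisse Vertex Operator Algebras:\\ Holonomic Modules and Dual Fusion Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{-1}
\maketitle

\begin{abstract}
Let $\Vbb$ be an $\Nbb$-graded vertex operator algebra (VOA), and let $\fx$ be a compact Riemann surface with $N$ incoming and $M$ outgoing marked points. Gui and Zhang proved that if $\Vbb$ is $C_2$-cofinite, fusion along $\fx$ sends grading-restricted $\Vbb^{\otimes N}$-modules to grading-restricted $\Vbb^{\otimes M}$-modules.

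We extend this theorem to all quasi-lisse VOAs, in every genus. The class preserved by fusion is that of holonomic modules. These are Noetherian, they include the grading-restricted modules, and they coincide with them when $\Vbb$ is $C_2$-cofinite. Among simple, finitely strongly generated VOAs of CFT type, the quasi-lisse hypothesis cannot be weakened. We also show that dual fusion products exist inside the grading-restricted category exactly when the Zhu algebra has a smallest ideal of finite codimension. This holds for the quasi-lisse quotients of affine VOAs and affine $W$-algebras.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper removes the $C_2$-cofiniteness assumption from the existence theorem for dual fusion products in \cite{GZ1}, replacing it with the quasi-lisse condition. We first recall that theorem, then state our results and describe the method.

\subsection{Dual fusion products in the $C_2$-cofinite case}

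Let $\Vbb=\bigoplus_{n\in\Nbb}\Vbb(n)$ be a VOA with $\dim\Vbb(n)<+\infty$. Fix a compact Riemann surface with distinct marked points and local coordinates
\begin{align*}
\fx=(y_1,\dots,y_M;\theta_1,\dots,\theta_M|C|x_1,\dots,x_N;\eta_1,\dots,\eta_N).
\end{align*}
The $y_j$ are outgoing and the $x_i$ are incoming. Each component of $C$ is required to contain some $x_i$. Spaces of conformal blocks are denoted by $\ST_\fx^*(-)$.

\begin{thm}[{\cite[Thm.~0.5]{GZ1}}]\label{GZ}
Assume that $\Vbb$ is $C_2$-cofinite. Let $\Wbb$ be a grading-restricted generalized $\Vbb^{\otimes N}$-module. Then there are a grading-restricted generalized $\Vbb^{\otimes M}$-module $\Ybb$ and $\gimel\in\ST^*_\fx(\Wbb\otimes\Ybb)$ such that
\begin{align}\label{univ}
\mathrm{Hom}_{\Vbb^{\otimes M}}(\Xbb,\Ybb)\rightarrow\ST_\fx^*(\Wbb\otimes\Xbb)\qquad f\mapsto\gimel\circ(\idt\otimes f)
\end{align}
is bijective for every grading-restricted generalized $\Vbb^{\otimes M}$-module $\Xbb$.
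\end{thm}

The module $\Ybb$ is an explicit subspace $\bbs_\fx(\Wbb)$ of $\Wbb^*$, called the \textbf{dual fusion product}. Thm.~\ref{GZ} underlies the sewing-factorization theorem of \cite{GZ3}. For $M=0$ it says that spaces of conformal blocks are finite-dimensional, cf. \cite{AN03,DGT24}.

Less is known without $C_2$-cofiniteness. For spheres with one outgoing point, fusion products exist under $C_1$-cofiniteness conditions \cite{Hua09,Miy14,Hua25}. Following \cite{AK18}, $\Vbb$ is called \textbf{quasi-lisse} if the Poisson algebra $R=\Vbb/C_2(\Vbb)$ is finitely generated and $X=\Specm R$ has finitely many symplectic leaves. For such VOAs, finiteness theorems in genus one without outgoing points are proved in \cite{AK18,AvEL26,SYZ26}.

There is an obstruction to extending Thm.~\ref{GZ} directly. Let $\fq=(\infty,0|\mathbb P^1|1)$, with the standard coordinates. Then $\bbs_\fq(\Vbb)$ contains the full dual of the Zhu algebra $A=A(\Vbb)$. So it can be grading-restricted only if $\dim A<+\infty$. If $\Vbb$ is simple, finitely strongly generated, and of CFT type, this forces $\Vbb$ to be $C_2$-cofinite by \cite[Thm.~1]{DGRZ26}.

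\subsection{Fusion products of quasi-lisse VOAs}

We therefore enlarge the class of modules. A \textbf{lower-bounded module} is a generalized module whose weights have real parts bounded below. Its weight spaces may be infinite-dimensional. If $\Wbb$ is a lower-bounded $\Vbb^{\otimes N}$-module, its \textbf{head} $\hd(\Wbb)$ is its quotient by the images of all modes that strictly raise the weight. The zero modes make $\hd(\Wbb)$ an $A^{\otimes N}$-module.

\begin{df}
Let $\Vbb$ be quasi-lisse. A lower-bounded $\Vbb^{\otimes N}$-module is \textbf{holonomic} if its head is holonomic in the sense of Losev \cite{Los17}. This means that the head is finitely generated over $A^{\otimes N}$, and that its characteristic variety meets each leaf of $X^N$ in an isotropic subvariety.
\end{df}

The following is the main result of this paper.

\begin{thm}\label{main}
Assume that $\Vbb$ is quasi-lisse. Let $\Wbb$ be a holonomic $\Vbb^{\otimes N}$-module, for example a grading-restricted one. Then $\bbs_\fx(\Wbb)$ is the contragredient of a holonomic $\Vbb^{\otimes M}$-module $\boxtimes_\fx(\Wbb)$. In particular, $\boxtimes_\fx(\Wbb)$ and all its submodules are finitely generated. If $\Ybb=\bbs_\fx(\Wbb)$ and $\gimel$ is the evaluation pairing, then \eqref{univ} is bijective for every lower-bounded $\Xbb$.
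\end{thm}

\begin{proof}
The first statement is Thm.~\ref{dual}. Grading-restricted modules and submodules are treated in Prop.~\ref{serre}. The universal property is Thm.~\ref{structure}-(3).
\end{proof}

If $\Vbb$ is $C_2$-cofinite, holonomic means grading-restricted (Prop.~\ref{serre}), and we recover Thm.~\ref{GZ}. For $M=0$, Thm.~\ref{main} says that $\ST_\fx^*(\Wbb)$ is finite-dimensional, although the weight spaces of $\Wbb$ need not be.

\begin{eg}
Simple affine VOAs of admissible level are quasi-lisse, cf. \cite{AK18}. All their highest weight modules are holonomic, because the nilradical of a Borel subalgebra meets each nilpotent orbit in an isotropic subvariety \cite[Thm.~3.3.7]{CG97}.
\end{eg}

\subsection{The grading-restricted category; sharpness}

One can also ask for the conclusion of Thm.~\ref{GZ} word for word, allowing $\Ybb$ to be smaller than $\bbs_\fx(\Wbb)$. This turns out to depend only on the Zhu algebra.

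\begin{thm}\label{main2}
Assume that $\Vbb$ is quasi-lisse. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item The conclusion of Thm.~\ref{GZ} holds for every $\fx$ and every holonomic $\Wbb$.
\item It holds for $\fx=\fq$ and $\Wbb=\Vbb$.
\item $A$ has a smallest two-sided ideal of finite codimension.
\end{enumerate}
These conditions are satisfied in each of the following cases.
\begin{enumerate}[label=(\arabic*)]
\item $A$ is a quotient of a finite $W$-algebra $U(\fk g,f)$, where $\fk g$ is semisimple and $f=0$ is allowed.
\item For some $h\in\Vbb(1)$, the operator $Y(h)_0$ is diagonalizable with integer eigenvalues, and the resulting $\Cbb^\times$-action on $X$ has finitely many fixed points.
\item Every finite-dimensional $A$-module is semisimple.
\end{enumerate}
\end{thm}

By \cite{DSK06}, case (1) covers the quasi-lisse quotients of affine VOAs and of $\Nbb$-graded affine $W$-algebras of $\fk g$. We have not been able to decide whether (c) holds for every quasi-lisse VOA. Thm.~\ref{main} does not depend on it.

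The hypothesis of Thm.~\ref{main} is necessary in the following sense.

\begin{pp}\label{sharp}
Let $\Vbb$ be simple, finitely strongly generated, and of CFT type. Suppose that the characteristic variety of the truncated fusion product $T_\fq(\Vbb)$ (see \eqref{Tdef}) meets only finitely many leaves of $X^2$. Then $\Vbb$ is quasi-lisse.
\end{pp}

\subsection{Outline of the proof}

The head of $\boxtimes_\fx(\Wbb)$ is a quotient $T$ of $\Wbb$. In the $C_2$-cofinite case one bounds $T$ by taking leading terms of its defining relations. In our case these leading terms do not suffice. We instead collect generators of $T$ into a formal power series $\Psi$ and study the differential equations satisfied by $\Psi$.

A point of the characteristic variety of this system gives a twisted map from $C-\{x_\blt\}$ to $X$. The Liouville form of $X$ then produces a $1$-form on the curve, and the residue theorem shows that the characteristic variety is isotropic (Ch.~\ref{ch4}). For this we need to know that no poles appear where the map crosses a smaller leaf (Ch.~\ref{ch2}). In Ch.~\ref{ch3} we show that isotropy persists along a family of filtrations, which gives a $b$-function and the holonomicity of $T$. Ch.~\ref{ch5} passes from $T$ to the whole fusion product.

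Several ideas come from elsewhere. Thm.~\ref{main} is analogous to the holonomicity of skein modules due to Jordan and Romaidis \cite{JR25}. The residue argument is modelled on the isotropy of the global nilpotent cone \cite{Lau88}. The use of $b$-functions for restrictions goes back to Kashiwara \cite{Kas78}. The family of filtrations is Laurent's \cite{Lau87}, and Lem.~\ref{wall} is a version of the Gr\"obner fan argument of \cite{ACG00}. The use of duality in Prop.~\ref{canonical} is in the spirit of \cite{Kov00}.

\subsection{Notations}

\begin{itemize}
\item $\SX=\sum_ix_i$ and $\DX=\sum_jy_j$. We view $C$ as a projective curve. Then $C^\circ=C-\SX$ is affine, and sections over $C^\circ$ are understood to be algebraic.
\item $\Vbb^{\leq k}=\bigoplus_{n\leq k}\Vbb(n)$. The vertex operator of the $i$-th tensor factor is $Y_i$.
\item For homogeneous $v$ we put $o_{i,n}(v)=Y_i(v)_{\wt v-1+n}$, which lowers weights by $n$. We drop $i$ when there is only one factor.
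\item For $a\in\Nbb^N$, $\Omega_a(\Wbb)$ is the common kernel of all $o_{i,n}(v)$ with $n>a_i$. A weak $\Vbb^{\times N}$-module (a space with $N$ commuting weak $\Vbb$-module structures) is \textbf{weakly-admissible} if it is the union of its subspaces $\Omega_a$. It is \textbf{admissible} if it has a compatible $\Nbb^N$-grading.
\item $\mathrm V(I)$ is the zero set of an ideal $I$.
\end{itemize}
Except in the proof of Prop.~\ref{sharp}, \emph{$\Vbb$ is quasi-lisse from now on}.

\section{Holonomic modules and partial conformal blocks}

\subsection{Holonomic modules over filtered algebras}

Call an $\Nbb$-filtered algebra $B$ \textbf{leaf-finite} if $\gr B$ is commutative and finitely generated, and $\Specm\gr B$ has finitely many leaves for the induced Poisson bracket of degree $-1$. The leaves are then smooth locally closed subvarieties, and every irreducible closed Poisson subvariety is the closure of a leaf \cite{BG03}.

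The \textbf{characteristic variety} $\Ch(T)$ of a finitely generated $B$-module $T$ is the support of $\gr T$ for a good filtration. A closed set $\Sigma$ is \textbf{isotropic} if, for each leaf $S$, the symplectic form vanishes on the smooth locus of $\Sigma\cap S$. Closed subsets of isotropic sets are isotropic. The module $T$ is \textbf{holonomic} if $\Ch(T)$ is isotropic. This property passes to subquotients and extensions.

The images $F_kA$ of $\Vbb^{\leq k}$ filter $A$, and there is a surjection of graded Poisson algebras $R\rightarrow\gr A$, cf. \cite[Sec.~4]{AK18}. So tensor products of copies of $A$ and $A^{\mathrm{op}}$ are leaf-finite. The zero modes make $\Omega_0(\Wbb)$ an $A^{\otimes N}$-module for every weak $\Vbb^{\times N}$-module $\Wbb$ \cite{Zhu96,DLM98}. We fix a finite set $\Ebb\subset\Vbb$ of homogeneous vectors whose images generate $R$.

\subsection{$\bbs_\fx(\Wbb)$ for admissible modules}

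Let $\SV=\bigcup_k\SV^{\leq k}$ be the sheaf of VOAs on $C$. It satisfies $\SV^{\leq k}/\SV^{\leq k-1}=\Vbb(k)\otimes\omega_C^{-k}$. For $a\in\Nbb^M$, let $\SV_a$ be the subsheaf which equals $\SV$ outside $\DX$ and is generated near $y_j$ by the sections $\theta_j^{a_j+\wt v}v$. Meromorphic sections $\sigma$ of $\SV\otimes\omega_C$ act on $\Wbb$ by
\begin{align*}
\sigma\cdot w=\sum\nolimits_i\Res_{\eta_i=0}Y_i(\sigma,\eta_i)w.
\end{align*}
As in \cite[Def.~2.7]{GZ1}, put
\begin{align*}
\ST_{\fx,a}(\Wbb)=\Wbb\big/H^0(C^\circ,\SV_a\otimes\omega_C)\cdot\Wbb,\qquad \bbs_\fx(\Wbb)=\bigcup\nolimits_a\ST_{\fx,a}(\Wbb)^*\ \subset\Wbb^*.
\end{align*}

\begin{thm}\label{structure}
Let $\Wbb$ be an admissible $\Vbb^{\times N}$-module.
\begin{enumerate}[label=(\arabic*)]
\item $\bbs_\fx(\Wbb)$ is a weak $\Vbb^{\times M}$-module, and $\Omega_a(\bbs_\fx(\Wbb))=\ST_{\fx,a}(\Wbb)^*$.
\item Let $\phi\in\bbs_\fx(\Wbb)$ and $\sigma\in H^0(C^\circ-\DX,\SV\otimes\omega_C)$. Then $\sum_j(\sigma*_j\phi)(w)=-\phi(\sigma\cdot w)$, where $*_j$ is the residue action at $y_j$.
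\item For $\Ybb=\bbs_\fx(\Wbb)$ and the evaluation pairing $\gimel$, the map \eqref{univ} is bijective for every weakly-admissible $\Xbb$.
\end{enumerate}
\end{thm}

\begin{proof}
This is proved in \cite[Sec.~3.1--3.3]{GZ1} when the graded pieces of $\Wbb$ are finite-dimensional. That assumption enters only in Step 4 of the proof of the propagation theorem \cite[Thm.~2.42]{GZ1}, which uses sewing. We replace that step by a direct argument.

As in that step, it suffices to treat a single surface. Let $\phi\in\ST_{\fx,a}(\Wbb)^*$. Steps 1--3 give meromorphic functions $\wr\phi(u,w)$ whose expansion at $x_i$ is $\phi(Y_i(u,z)w)$. For each unmarked point $z$, and each section $\sigma_z$ of $\SV_a\otimes\omega_C$ on $C^\circ-\{z\}$, we must show that
\begin{align}\label{prop}
\wr\phi(\sigma_z*_zu,w)|_z+\wr\phi(u,\sigma_z\cdot w)|_z=0.
\end{align}
Fix $z_0$ and $\sigma_{z_0}$. Choose a connected affine open set $U\subset C$ containing $z_0$ and some $x_i$, but no other marked point. Since $C^\circ\times U$ is affine, $\sigma_{z_0}$ extends to an algebraic family $(\sigma_z)_{z\in U}$ with poles along the diagonal. Near $z=x_i$, expand $\sigma_z=\sum_{n\geq0}\sigma^{(n)}z^n$, where $\sigma^{(n)}\in H^0(C^\circ,\SV_a\otimes\omega_C)$. The Jacobi identity gives, in $\Wbb((z))$,
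\begin{align*}
Y_i(\sigma_z*_zu,z)w+Y_i(u,z)(\sigma_z\cdot w)=\sum\nolimits_nz^n\,\sigma^{(n)}\cdot Y_i(u,z)w.
\end{align*}
The functional $\phi$ kills the RHS. So the LHS of \eqref{prop} has zero Laurent expansion at $x_i$. Since $U$ is connected, it vanishes at $z_0$.
\end{proof}

Since $C^\circ$ is affine, finitely many Laurent coefficients of $\sigma$ at each $y_j$ can be prescribed. So by (2), each mode restricted to $\ST_{\fx,a}(\Wbb)^*$ is the transpose of the action of a section on $\Wbb$. In particular, the \textbf{truncated fusion product}
\begin{align}\label{Tdef}
T_\fx(\Wbb)=\ST_{\fx,0,\dots,0}(\Wbb)
\end{align}
is a right $A^{\otimes M}$-module, and the functor $T_\fx$ is right exact. Explicitly, for $v\in\Vbb(k)$ choose a section $\sigma_{v,j}$ of $\SV^{\leq k}\otimes\omega_C$ on $C^\circ-\DX$ which agrees to high order with $v\theta_j^{k-1}d\theta_j$ at $y_j$, and with $0$ at the other outgoing points. Then $[v]$ in the $j$-th factor acts on $T_\fx(\Wbb)$ as $-\sigma_{v,j}$.

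\section{The Liouville form}\label{ch2}

Let $E$ be the Euler derivation of $R$, and write $H_a=\{a,\cdot\}$. Since there are finitely many leaves, the grading action of $\Cbb^\times$ preserves each leaf $S$. So $S$ carries a unique $1$-form $\lambda_S$ such that $\lambda_S(H_a)=\Delta a$ for all $a\in R$ of degree $\Delta$. It has degree $1$. Evaluating on the fields $H_b$, one finds
\begin{align}\label{liou}
\mathrm{Lie}_{H_a}\lambda_S=(\Delta-1)da,\qquad\iota_{H_a}d\lambda_S=-da,\qquad\iota_Ed\lambda_S=\lambda_S.
\end{align}
Thus $d\lambda_S$ is the symplectic form of $S$.

\subsection{Normalized leaf closures have canonical singularities}

Let $\dim S=2d$, and let $Z$ be the normalization of $\ovl S$. It is an affine cone with vertex $o$. The complement of $S$ in $Z$ has codimension at least $2$. Hence the fields $H_a$ extend to $Z$, and $\varpi=(d\lambda_S)^d$ generates $\omega_Z$. The form $\varpi$ has degree $d$.

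Let $\pi:\wtd Z\rightarrow Z$ be a functorial resolution. It is $\Cbb^\times$-equivariant, it is an isomorphism over $S$, and every vector field on $Z$ lifts to it \cite[Cor.~4.7]{GKK10}.

\begin{pp}\label{canonical}
$\varpi$ is regular on $\wtd Z$. Thus $Z$ has canonical singularities.
\end{pp}

\begin{proof}
We argue by induction on $d$. The case $d=0$ is trivial. Write $\pi_*\omega_{\wtd Z}=\fk j\varpi$, where $\fk j$ is a graded ideal of $\MO_Z$ stable under all $H_a$.

Step 1. We claim that
\begin{align}\label{van}
H^i_{\pi^{-1}(o)}(\MO_{\wtd Z})=0\text{ for }i<2d,\qquad H^i_o(\fk j)\text{ lies in degrees}\leq-d\text{ for all }i.
\end{align}
The Grauert--Riemenschneider theorem says that $R^q\pi_*\omega_{\wtd Z}=0$ for $q>0$. By local duality this gives the first statement. It also shows that $H_o^i(\fk j\varpi)$ is the graded dual of $H^{2d-i}(\wtd Z,\MO)$. So it suffices to show that the latter has no negative degrees.

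After making the $\Cbb^\times$-action effective, we have $\MO(Z)=\bigoplus_{k\geq0}H^0(\lfloor kL\rfloor)$ for an ample $\mathbb Q$-divisor $L$ on $\mathrm{Proj}\,\MO(Z)$ \cite{Dem88}. Pull $L$ back to a log resolution $P$. Then $\Spec_P\bigoplus_{k\geq0}\MO_P(\lfloor kL\rfloor)$ is proper and birational over $Z$. Its singularities are toric, hence rational. Therefore $H^q(\wtd Z,\MO)=\bigoplus_{k\geq0}H^q(P,\lfloor kL\rfloor)$, which proves \eqref{van}.

Step 2. Suppose $\fk j\neq\MO_Z$. Let $F$ be a component of $\mathrm V(\fk j)$ of maximal dimension. It is finite over the closure of a leaf $S'$ of dimension $2d'<2d$. Choose a smooth variety $F'$ and a proper generically finite surjection $F'\rightarrow F$ that factors through $\wtd Z$.

By induction, $(d\lambda_{S'})^{d'}$ pulls back to a regular form on $F'$. Its trace is a nonzero element of degree $d'$ of the dualizing module of $F$. By local duality, it defines a functional $\ell$ on $H_o^{2d'}(\MO_F)$ which is nonzero in degree $-d'$ and factors through the local cohomology of $\MO_{F'}$. So the composite
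\begin{align*}
H_o^{2d'}(\MO_Z)\rightarrow H_o^{2d'}(\MO_Z/\fk j)\rightarrow H^{2d'}_o(\MO_F)\xrightarrow{\ \ell\ }\Cbb
\end{align*}
factors through $H^{2d'}_{\pi^{-1}(o)}(\MO_{\wtd Z})=0$. But the first arrow is onto in degree $-d'>-d$ by \eqref{van}, and the second is onto because $\dim\mathrm V(\fk j)=2d'$. This is a contradiction.
\end{proof}

\subsection{The Liouville form commutes with specialization}

\begin{df}
Let $\MO$ be a domain over $\Cbb$ with a $\Cbb$-linear derivation $\delta$, and let $\varphi:R\rightarrow\MO$ be a homomorphism. Over the fraction field of $\MO$, $\varphi$ is a point of a unique leaf $S$, and $\delta\circ\varphi$ is a tangent vector to $S$ at this point. We let $\lambda(\varphi,\delta)$ be the value of $\lambda_S$ on this vector.
\end{df}

This is compatible with inclusions of domains. If $c\neq0$ and $\delta c=0$, and if $(c\cdot\varphi)(v)=c^{\wt v}\varphi(v)$, then
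\begin{align}\label{scale}
\lambda(c\cdot\varphi,\delta)=c\,\lambda(\varphi,\delta).
\end{align}

\begin{pp}\label{special}
Let $\MO$ be a normal Noetherian domain. Then $\lambda(\varphi,\delta)\in\MO$. If $\fk p$ is a $\delta$-stable prime of height one, the class of $\lambda(\varphi,\delta)$ modulo $\fk p$ is $\lambda(\varphi\bmod\fk p,\delta)$.
\end{pp}

\begin{proof}
By \cite[Thm.~5.2]{Keb13}, reflexive differential forms can be pulled back functorially along all morphisms of varieties with klt singularities. This pullback agrees with the usual one at smooth points that map to smooth points. By Prop.~\ref{canonical}, it applies to $\lambda_S$ on $Z$. We get a regular form $\wtd\lambda$ on $\wtd Z$, which satisfies $\wtd\lambda(H_a)=\Delta a$ by continuity.

Let $S'\subset\ovl S$ be a leaf, and let $S''$ be its reduced preimage in $Z$. The components and the singular locus of $S''$ are stable under all $H_a$. Hence $S''$ is smooth and \'etale over $S'$. Let $\lambda''$ be the pullback of $\lambda_S$ to $S''$. By functoriality, $\wtd\lambda$ agrees with $\pi^*\lambda''$ on every smooth subvariety of $\pi^{-1}(S'')$. The fields $H_a$ are tangent to the components of $\pi^{-1}(S'')$, so $\lambda''(H_a)=\Delta a$. Thus $\lambda''$ is the pullback of $\lambda_{S'}$. We conclude that on every smooth subvariety of $\wtd Z$ lying over $S'$, the form $\wtd\lambda$ is the pullback of $\lambda_{S'}$.

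To prove the proposition, we may assume that $\MO$ is a discrete valuation ring. Let $S$ be the leaf of $\varphi$. By properness, $\Spec\MO\rightarrow\ovl S$ lifts to $\wtd Z$, and $\lambda(\varphi,\delta)$ is the contraction of $\wtd\lambda$ with $\delta$. So it belongs to $\MO$, and the previous paragraph identifies its residue class.
\end{proof}

\begin{co}\label{flow}
Let $\MO=K[[s]]$ for a field $K\supset\Cbb$. Let $u\in s\MO$, and let $a\in R$ have degree $\Delta$. Put $\varphi'=\sum_{k\geq0}\frac{u^k}{k!}\varphi\circ H_a^k$. Then
\begin{align*}
\lambda(\varphi',\delta)=\lambda(\varphi,\delta)+\Delta\,\varphi(a)\,\delta u+(\Delta-1)\,u\,\delta\varphi(a).
\end{align*}
\end{co}

\begin{proof}
Let $U$ be an indeterminate. The formal flow $\exp(UH_a)$ preserves each leaf. By \eqref{liou}, it pulls $\lambda_S$ back to $\lambda_S+\Delta a\,dU+(\Delta-1)U\,da$. Evaluate this on the derivation $\delta+(\delta u)\partial_U$ of $\MO[[U]]$, and apply Prop.~\ref{special} to the prime $(U-u)$.
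\end{proof}

Let $\Lambda$ be a signed sum of the forms $\lambda$ on the factors of $X^M$, plus a polynomial $1$-form on $\Cbb^{2n}$. We say that $\Lambda$ \textbf{vanishes on} a closed set $\Sigma\subset X^M\times\Cbb^{2n}$ if $\Lambda(\chi,\delta)=0$ for all field-valued points $\chi$ of $\Sigma$ and all $\delta$.

\begin{co}\label{test}
If $\Lambda$ vanishes at the generic point of each component of $\Sigma$, then it vanishes on $\Sigma$.
\end{co}

\begin{proof}
Let $\Sigma''$ be a prime divisor in an irreducible subvariety $\Sigma'$. Choose a prime divisor over it in the normalization of $\Sigma'$. Every derivation of $\Cbb(\Sigma'')$ lifts to a derivation of the corresponding valuation ring that preserves the maximal ideal. By Prop.~\ref{special}, generic vanishing on $\Sigma'$ implies generic vanishing on $\Sigma''$. Now use induction on the codimension.
\end{proof}

\begin{rem}\label{conic}
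In our applications, $d\Lambda$ is the symplectic form of each leaf, and $\Lambda=\iota_{E'}d\Lambda$ for an Euler field $E'$. So if $\Lambda$ vanishes on $\Sigma$, then $\Sigma$ is isotropic. The converse holds when $E'$ is tangent to $\Sigma$.
\end{rem}

\section{A criterion for holonomicity}\label{ch3}

\subsection{Variation of initial ideals}

\begin{sett}\label{bigr}
Let $G=\bigoplus_{m\in\Zbb,k\in\Nbb}G_{m,k}$ be a finitely generated commutative bigraded algebra. Let $\mc D$ be an algebra with inclusions of vector spaces $G\subset\mc D\subset\prod G_{m,k}$. Fix $\rho\in(0,+\infty]$. For $0\leq r<\rho$, the \textbf{$r$-weight} of $G_{m,k}$ is $m+rk$. We assume:
\begin{itemize}
\item Each $P\in\mc D$ has only finitely many nonzero components of $r$-weight above any given bound. The sum of those of top weight is written $\ini_rP$.
\item For $0<r<\rho$, the $r$-weight defines an algebra filtration of $\mc D$ whose associated graded algebra is $G$.
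\end{itemize}
\end{sett}

Let $\ini_r^+P$ (resp. $\ini_r^-P$) be the component of $\ini_rP$ with largest (resp. smallest) $k$. It equals $\ini_{r'}P$ when $r'$ is slightly larger (resp. smaller) than $r$. For a left ideal $J\subset\mc D$, let $J_r$ and $J_r^\pm$ be the spans of the corresponding initial terms of its elements. Then $J_r^+$ is an ideal of $G$ for $r\geq0$, and so are $J_r$ and $J_r^-$ for $r>0$. All three coincide if $r$ is irrational.

\begin{lm}\label{wall}
If $r'<r$ is close enough to $r$, then $J_{r'}\supset J_r^-$. If $r'>r$ is rational and close enough to $r$, then $J_{r'}=J_r^+$.
\end{lm}

\begin{proof}
The inclusions $J_{r'}\supset J_r^\pm$ hold because $J_r^\pm$ is finitely generated. Let $r'>r$ be rational with $J_{r'}\supset J_r^+$, and let $Q$ be a bigraded linear complement of $J_r^+$ in $G$. If $J_{r'}\neq J_r^+$, some $P\in J$ has $0\neq q=\ini_{r'}P\in Q$.

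Choose $c$ smaller than the $r$-weights of the components of $q$. The $r'$-weights form a discrete set. So by subtracting finitely many elements of $J$ of lower $r'$-weight, we can arrange that every component of $P$ of $r'$-weight $\geq c$ lies in $Q$. The other components have $r$-weight $<c$, since $k\geq0$. Hence $0\neq\ini_r^+P\in Q\cap J_r^+$, which is impossible.
\end{proof}

We use \textbf{Gabber's theorem} in the following form. Suppose that a $\Zbb$-filtered $\Cbb$-algebra has a commutative Noetherian associated graded algebra, and that commutators lower the degree by $\ell\geq1$. Then for each left ideal $J$, the minimal primes of $\gr J$ are closed under the Poisson bracket of degree $-\ell$. This is \cite[Thm.~II]{Gab81}, applied to the Rees algebra modulo $\hbar^{2\ell}$.

\subsection{Endomorphisms of holonomic modules are algebraic}

\begin{pp}\label{alg}
Let $B$ be leaf-finite, and let $\vartheta$ be an endomorphism of a cyclic holonomic $B$-module $\mc N$. Then $b(\vartheta)=0$ for some nonzero $b\in\Cbb[z]$.
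\end{pp}

\begin{proof}
Let $z$ act as $\vartheta$, and let $J\subset\mc D=B[z]$ be the annihilator of a generator of the $B$-module $\mc N$. After splitting the filtration of $B$, we are in Setting~\ref{bigr} with $G=(\gr B)[z]$ and $\rho=+\infty$. Here $m$ is the degree in $\gr B$ and $k$ is the degree in $z$. In this example $\gr\mc D=G$ also for $r=0$.

For large $r$ we have $z\in J_r$. Let $r\geq0$ be the smallest number such that $z\in\sqrt{J_{r'}}$ for all rational $r'>r$. By Lem.~\ref{wall}, $J_r^+$ contains a power of $z$. So $J_r$ contains a monic polynomial in $z$, and $\mathrm V(J_r)$ is finite over $\Ch(\mc N)$.

We claim that $z$ is constant on each component $\Sigma$ of $\mathrm V(J_r)$. If $r$ is irrational, this follows from $J_r=J_r^+$. Otherwise, let $S$ be the leaf below the generic point of $\Sigma$. Then $\dim\Sigma\leq\frac12\dim S$. By Gabber's theorem, $T\Sigma\cap TS$ is coisotropic in $TS$ at a general point. Hence $T\Sigma\subset TS$, which proves the claim.

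If $r>0$, homogeneity forces these constants to be zero. Then a power of $z$ lies in $J_r^-$, which contradicts the choice of $r$ by Lem.~\ref{wall}. So $r=0$, and $J_0$ contains a nonzero $b\in\Cbb[z]$. Since $0$ is the lowest filtration degree, $b\in J$.
\end{proof}

\subsection{The criterion}

Let $\mc A=(A^{\mathrm{op}})^{\otimes M}$. Fix positive integers $\Delta_1,\dots,\Delta_n$. Let $B$ be the tensor product of $\mc A$ with the Weyl algebra in $\xi_1,\dots,\xi_n$ and $\partial_l=\partial/\partial\xi_l$. Assign bidegrees $(m,k)$ by
\begin{align*}
\deg\xi_l=(-\Delta_l,1),\qquad\deg\partial_l=(\Delta_l,0),\qquad\deg(\gr_k\mc A)=(0,k).
\end{align*}
Then $m$ defines a grading $B=\bigoplus B_m$, and $k$ defines a filtration for which $B$ is leaf-finite. Put $G=\gr B=(\gr\mc A)[p,\xi]$, where $p_l$ is the symbol of $\partial_l$.

Call $m+k$ the \textbf{order}. Let $\mc D$ be the algebra of series $\sum_{\beta\in\Nbb^n}\xi^\beta P_\beta$ of bounded order, where $P_\beta\in\mc A[\partial]$. After splitting the filtration of $\mc A$, it satisfies Setting~\ref{bigr} with $\rho=1$. The order filtration corresponds to $r=1$, and its associated graded algebra is
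\begin{align*}
\gr\mc D=\bigoplus\nolimits_c\prod\nolimits_{m+k=c}G_{m,k}.
\end{align*}
For a left ideal $J$, put $J_1=\gr J$. Define $J_1^-\subset G$ by taking components of smallest $k$, as before. Again $J_r\supset J_1^-$ when $r<1$ is close to $1$.

For $0<r\leq1$, consider on $X^M\times\Cbb^{2n}$ the form
\begin{align*}
\Lambda_r=-\sum_{j=1}^M\lambda_j+\sum_{l=1}^n\Big(\frac{\Delta_l}rp_l\,d\xi_l+\Big(\frac{\Delta_l}r-1\Big)\xi_l\,dp_l\Big),
\end{align*}
where $\lambda_j$ is $\lambda$ on the $j$-th factor. It is the Liouville form of $G$ for the grading $(m+rk)/r$. The minus sign comes from the opposite algebra.

An \textbf{arc of $J$} is a homomorphism $\chi:\gr\mc D/J_1\rightarrow K[[s]]$, for a field $K\supset\Cbb$, such that each $\chi(\xi_l)$ is divisible by $s$. Derivations of $K$ act on power series coefficientwise.

\begin{thm}\label{criterion}
Let $T$ be an $\mc A$-module generated by the coefficients of $\Psi\in T[[\xi]]$, and let $J\subset\mc D$ be the annihilator of $\Psi$. Suppose that $\Lambda_1(\chi,\delta)=0$ for every arc $\chi$ of $J$ and every $\delta\in\mathrm{Der}_\Cbb K$. Then $T$ is holonomic.
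\end{thm}

\begin{proof}
Step 1. Suppose that $r=1$, or that $0<r<1$ and $\Lambda_r$ vanishes on $\mathrm V(J_r)$. We show that $\mathrm V(J_r^-)$ is isotropic.

Let $\wht G$ be the completion of $G$ with respect to $k$, and let $\MO=\wht G/J_r\wht G$. This Noetherian ring has a decreasing filtration $\MO^{\geq k}$. Since $J_r\wht G\subset J_r+\wht G^{\geq k}$ for every $k$, we have $\gr\MO=G/J_r^-$. The Rees ring $\mc R=\bigoplus_{k\in\Zbb}\MO^{\geq k}u^{-k}$ is Noetherian, $u$ is not a zero divisor in it, and $\mc R/u\mc R=G/J_r^-$.

Let $\fk p$ be a minimal prime over $u$. Then $\mc R_{\fk p}$ has dimension one. So there is a local homomorphism $\mc R_{\fk p}\rightarrow K[[s]]$, with $K$ algebraically closed, sending $u$ to some $s^e$. Let $\chi$ be the induced map on $\wht G$. By assumption, $\Lambda_r(\chi,\delta)=0$.

Put $\chi'(f)=s^{-ek}\chi(f)$ for $f\in G_{m,k}$. Then $\chi'$ takes values in $K[[s]]$, and modulo $s$ it is a generic point of $\mathrm V(\fk p)$. By \eqref{scale}, $\Lambda_r(\chi',\delta)=s^{-e}\Lambda_r(\chi,\delta)=0$. Every derivation of the function field of $\mathrm V(\fk p)$ extends to $K$. So by Prop.~\ref{special}, $\Lambda_r$ vanishes at the generic point of $\mathrm V(\fk p)$. Now apply Cor.~\ref{test} and Rem.~\ref{conic}.

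Step 2. Suppose that $0<r<1$ and that $\mathrm V(J_r^+)$ is isotropic. We show that $\Lambda_r$ vanishes on $\mathrm V(J_r)$. For irrational $r$ this is Rem.~\ref{conic}. So let $r$ be rational.

Choose an integer $c$ larger than $1$ and all $\Delta_l$. The grading of $G$ by $m+ck$ is nonnegative and has finite-dimensional pieces. Let $I$ be the ideal of the closure of a leaf $S$. The ideal of top-degree terms of $J_r+I$ for this grading contains $J_r^++I$. Hence
\begin{align*}
\dim(\mathrm V(J_r)\cap\ovl S)\leq\dim(\mathrm V(J_r^+)\cap\ovl S)\leq\tfrac12\dim S.
\end{align*}
By Gabber's theorem, each component of $\mathrm V(J_r)$ is generically coisotropic in a leaf. So it is generically Lagrangian. It is also homogeneous for the $r$-weight, so $\Lambda_r$ vanishes at its generic point. Apply Cor.~\ref{test}.

Step 3. Let $r\in[0,1]$ be the smallest number such that $\mathrm V(J_{r'})$ is isotropic for all rational $r'\in(r,1)$. Suppose $r>0$. Then Step 1 applies to $r$; if $r<1$, this follows from Lem.~\ref{wall} and Step 2. Hence $\mathrm V(J_{r'})\subset\mathrm V(J_r^-)$ is isotropic for all $r'$ slightly smaller than $r$. If $r<1$, then $\mathrm V(J_r)$ is isotropic as well. This contradicts the choice of $r$.

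So $r=0$, and $\mathrm V(J_0^+)$ is isotropic by Lem.~\ref{wall}. Now $J_0$ is a graded left ideal of $B$, and $\gr J_0=J_0^+$. Thus $\mc N=B/J_0$ is a graded holonomic $B$-module.

Step 4. Consider the graded $\mc A$-module $\ovl{\mc N}=\mc N/\sum_l\xi_l\mc N$. Each $\ovl{\mc N}_m$ is generated by the finitely many $\partial^\alpha$ of degree $m$.

Let $\vartheta$ act on $\mc N_m$ as $m+\sum_l\Delta_l\xi_l\partial_l$. Then $\vartheta$ commutes with $B$, so $b(\vartheta)=0$ for some $b\neq0$ by Prop.~\ref{alg}. For $x\in\mc N_m$ we have $\vartheta x\equiv mx$ modulo $\sum_l\xi_l\mc N$. Hence $b(m)\ovl{\mc N}_m=0$, and only finitely many $\ovl{\mc N}_m$ are nonzero.

Let $T_m\subset T$ be generated by the vectors $\partial^\alpha\Psi|_{\xi=0}$ with $\partial^\alpha$ of degree $\leq m$. These submodules exhaust $T$. The map $P\mapsto P\Psi|_{\xi=0}$ kills $J$ and each $\xi_l\mc D$. So it induces surjections $\ovl{\mc N}_m\rightarrow T_m/T_{m-1}$. It remains to show that each $\ovl{\mc N}_m$ is holonomic.

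Step 5. The set $\Sigma=\{x:(x,0,0)\in\Ch(\mc N)\}$ is isotropic. Let $f\in\gr\mc A$ be homogeneous and zero on $\Sigma$. After replacing $f$ by a power, of degree $q$ say, we have $f\in\gr J_0+(p,\xi)$. Take the component of bidegree $(0,q)$ and lift it to $J_0$. We get
\begin{align*}
a+\sum\nolimits_{\beta\neq0}a_{\alpha\beta}\,\xi^\beta\partial^\alpha\in J_0\cap B_0,
\end{align*}
where $a\in F_q\mc A$ has symbol $f$ and $a_{\alpha\beta}\in F_{q-1}\mc A$. Multiply on the left by any $\partial^\mu$ of degree $m$. In $\ovl{\mc N}_m$ this gives $a\,\partial^\mu\in\sum_{\mu'}F_{q-1}\mc A\cdot\partial^{\mu'}$. So $f$ vanishes on $\Ch(\ovl{\mc N}_m)$. Therefore $\Ch(\ovl{\mc N}_m)\subset\Sigma$.
\end{proof}

\section{The truncated fusion product is holonomic}\label{ch4}

The goal of this chapter is to prove:

\begin{thm}\label{trunc}
Let $\Wbb$ be an admissible $\Vbb^{\times N}$-module generated by a vector $w_0\in\Omega_0(\Wbb)$ such that $A^{\otimes N}w_0$ is holonomic. Then $T=T_\fx(\Wbb)$ is a holonomic $\mc A$-module.
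\end{thm}

In Sec.~\ref{gen} and \ref{res} we assume that \emph{each component of $C$ contains an outgoing point}. We write $t$ for each coordinate $\eta_i$, and $[w]$ for the class of $w$ in $T$. Let $\mc L=\omega_C(\DX)$. Its fiber at $y_j$ is trivialized by $d\theta_j/\theta_j$.

\subsection{The generating series $\Psi$}\label{gen}

Let $\fk L_k$ be the span of the operators $\Res_tY_i(v,t)f(t)dt$, where $v\in\Vbb^{\leq k}$ and $f\in\Cbb((t))$. The commutator formula shows that $[\fk L_k,\fk L_{k'}]\subset\fk L_{k+k'-1}$. More precisely,
\begin{align}\label{comm}
[Y_i(a)_q,Y_i(v,t)]=t^qY_i(Y(a)_0v,t)+\text{terms with fields of lower weight}.
\end{align}
Let $F_k\Wbb$ be the sum of all $\fk L_{k_1}\cdots\fk L_{k_r}w_0$ with $k_1+\dots+k_r\leq k$. Then $\mc S=\gr\Wbb$ is a commutative graded algebra, and each operator in $\fk L_k$ acts on it as multiplication by its \textbf{symbol} in $\mc S_k$.

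For $v\in\Vbb(k)$, let $\gamma_i(v)\in t^{-k}\mc S_k[[t]]$ be the symbol of $Y_i(v,t)$. The formulas for normally ordered products show that $\gamma_i(Y(u)_{-1}v)=\gamma_i(u)\gamma_i(v)$ and $\gamma_i(Y(u)_{-2}v)=0$. So we have homomorphisms
\begin{align*}
\gamma_i:R\rightarrow\mc S((t)).
\end{align*}
In particular, $\mc S$ is generated by the coefficients of the $\gamma_i(a)$ with $a\in\Ebb$. The symbols of the zero modes give a homomorphism $R^{\otimes N}\rightarrow\mc S$, which factors through $\gr(A^{\otimes N}w_0)$.

Let $\fk G=H^0(C^\circ,\SV_0\otimes\omega_C)$, so that $T=\Wbb/\fk G\Wbb$. Since $C^\circ$ is affine, the weight $k$ leading parts of elements of $\fk G$ fill out $\Vbb(k)\otimes H^0(C^\circ,\mc L^{1-k}(-\DX))$. Together with those of the $\sigma_{a,j}$, they span a space containing $a\otimes H^0(C^\circ,\mc L^{1-k})$, for each $a\in\Ebb$ of weight $k$. Now
\begin{align*}
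\bigoplus\nolimits_i\Cbb((t))\Big/\Big(\bigoplus\nolimits_it^k\Cbb[[t]]+H^0(C^\circ,\mc L^{1-k})\Big)=H^1\big(C,\mc L^{1-k}(-k\SX)\big)
\end{align*}
is finite-dimensional. It is zero for $k=0$, because $\DX$ meets every component. So we can choose finitely many modes
\begin{align*}
\mathsf m_l=Y_{i_l}(a_l)_{q_l}\qquad(1\leq l\leq n),\qquad\Delta_l=\wt a_l\geq1,
\end{align*}
such that
\begin{align}\label{generate}
\text{$\mc S$ is generated by the symbols of $\fk G$, of the $\sigma_{a,j}$ ($a\in\Ebb$), and of the $\mathsf m_l$.}
\end{align}
Put
\begin{align*}
g_l=e^{\xi_{l+1}\mathsf m_{l+1}}\cdots e^{\xi_n\mathsf m_n},\qquad g=g_0,\qquad\Psi=[gw_0]\in T[[\xi]].
\end{align*}
By \eqref{generate} and induction on the filtration, the coefficients of $\Psi$ generate $T$ over $\mc A$. Let $J\subset\mc D$ be the annihilator of $\Psi$.

Give $\xi_l$ the order $1-\Delta_l$. Let $\wht\Wbb_c\subset\Wbb[[\xi]]$ consist of the series of order $\leq c$, and put $\wht{\mc S}=\bigoplus_c\wht\Wbb_c/\wht\Wbb_{c-1}\subset\mc S[[\xi]]$. If $\sigma\in\fk L_k$, then $g^{-1}\sigma g$ has order $\leq k$, and it acts on $\wht{\mc S}$ as multiplication by an element $\bk\sigma$. Moreover,
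\begin{align*}
g^{-1}\circ\partial_l\circ g=\partial_l+g_l^{-1}\mathsf m_lg_l,
\end{align*}
and $\partial_l$ maps $\wht\Wbb_c$ into $\wht\Wbb_{c+\Delta_l-1}$. So this operator has order $\leq\Delta_l$, and it acts on $\wht{\mc S}$ as multiplication by the symbol $\pi_l$ of $g_l^{-1}\mathsf m_lg_l$.

\begin{lm}\label{lift}
Let $\chi$ be an arc of $J$. Then there is a homomorphism $\wht\chi:\wht{\mc S}\rightarrow K[[s]]$ such that
\begin{align*}
\wht\chi(\xi_l)=\chi(\xi_l),\quad\wht\chi(\pi_l)=\chi(p_l),\quad\wht\chi\bk{-\sigma_{a,j}}=\chi(a^{(j)}),\quad\wht\chi\bk\sigma=0\quad(a\in\Ebb,\ \sigma\in\fk G).
\end{align*}
Here $a^{(j)}$ is the image of $a$ in the $j$-th factor of $\gr\mc A$.
\end{lm}

\begin{proof}
Let $\mc P$ be the graded algebra spanned by the order-homogeneous series in $\xi$ whose coefficients are polynomials in variables $p_l$ and $a^{(j)}$. It maps naturally to $\gr\mc D$. Define $\Phi:\mc P\rightarrow\wht{\mc S}$ by $p_l\mapsto\pi_l$ and $a^{(j)}\mapsto\bk{-\sigma_{a,j}}$.

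Let $\fk I\subset\wht{\mc S}$ be the ideal spanned by the homogeneous sums $\sum_\beta\xi^\beta h_\beta$ in which each $h_\beta$ is a finite sum of terms $\bk\sigma h$, with $\sigma\in\fk G$ and $h\in\mc S$. We have three facts.
\begin{enumerate}[label=(\roman*)]
\item $\wht{\mc S}=\Phi(\mc P)+\fk I$. This follows from \eqref{generate} by successive approximation in $\xi$.
\item Each element of $\fk I$ of order $c$ is the symbol of some $w\in\wht\Wbb_c$ with $[gw]=0$.
\item Let $f\in\mc P$ have order $c$, and let $\wht f\in\mc D$ be obtained by ordering its monomials. Then $\wht f\Psi=[gw]$ for some $w\in\wht\Wbb_c$ with symbol $\Phi(f)$.
\end{enumerate}
Suppose that $f$ has order $c$ and $\Phi(f)\in\fk I$. By (ii) and (iii), $\wht f\Psi\in[g\wht\Wbb_{c-1}]$. Using (i) as well, we find successively $f_1,f_2,\dots\in\mc P$ of orders $c-1,c-2,\dots$ such that
\begin{align*}
(\wht f+\wht f_1+\dots+\wht f_k)\Psi\in[g\wht\Wbb_{c-k-1}].
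\end{align*}
A series of very negative order involves only high powers of $\xi$. So $\wht f+\sum_k\wht f_k$ converges in $\mc D$ and kills $\Psi$. Hence $f$ maps into $J_1$. Therefore $\chi$ descends to $\mc P/\Phi^{-1}(\fk I)=\wht{\mc S}/\fk I$.
\end{proof}

\subsection{The residue computation}\label{res}

\begin{pp}\label{isotropy}
$\Lambda_1(\chi,\delta)=0$ for every arc $\chi$ of $J$ and every $\delta\in\mathrm{Der}_\Cbb K$.
\end{pp}

\begin{proof}
We write $\xi_l,p_l$ for their images under $\chi$, and omit $\delta$ from $\lambda(-,\delta)$. Since $\xi_l\in sK[[s]]$, the map $\wht\chi$ can be applied term by term to homogeneous series. Applying it to the symbol of $g_l^{-1}Y_i(v,t)g_l$ defines homomorphisms
\begin{align*}
\varphi_i^l:R\rightarrow K((t))[[s]]\qquad(0\leq l\leq n).
\end{align*}

Step 1. We have $\varphi_i^n=\wht\chi\circ\gamma_i$. So $t\cdot\varphi_i^n$ takes values in $K[[s,t]]$. Setting $t=0$ in these $N$ maps gives a point of $\Ch(A^{\otimes N}w_0)$, which is conic and isotropic. By \eqref{scale}, Prop.~\ref{special}, and Rem.~\ref{conic},
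\begin{align*}
\sum\nolimits_i\Res_t\lambda(\varphi_i^n)dt=\sum\nolimits_i\lambda\big((t\cdot\varphi_i^n)|_{t=0}\big)=0.
\end{align*}

Step 2. If $i\neq i_l$, then $\varphi_i^{l-1}=\varphi_i^l$. If $i=i_l$, then by \eqref{comm}, $\varphi_i^{l-1}$ is obtained from $\varphi_i^l$ by the flow of $H_{a_l}$ for time $u=-\xi_lt^{q_l}$. Also $p_l=\Res_tt^{q_l}\varphi_{i_l}^l(a_l)dt$. So Cor.~\ref{flow} and Step 1 give
\begin{align}\label{incoming}
\sum\nolimits_i\Res_t\lambda(\varphi_i^0)dt=-\sum\nolimits_l\big(\Delta_lp_l\,\delta\xi_l+(\Delta_l-1)\xi_l\,\delta p_l\big).
\end{align}

Step 3. If a section $\sigma$ of $\SV^{\leq k}\otimes\omega_C$ has leading part $\sum_vv\otimes f_v$, then
\begin{align}\label{pair}
\wht\chi\bk\sigma=\sum\nolimits_{i,v}\Res_{x_i}\big(f_v\,\varphi_i^0(v)dt^k\big).
\end{align}
This is zero for $\sigma\in\fk G$. Note that $\mc L^{1-k}(-\DX)=\omega_C\otimes\mc L^{-k}$. Apply the strong residue theorem (i.e., Serre duality) on $C_K=C\otimes_\Cbb K$ to each coefficient of $s$. It shows that for $v\in\Vbb(k)$, the series $\varphi_i^0(v)dt^k$ are the expansions of a unique
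\begin{align*}
\varphi(v)\in H^0(C^\circ_K,\mc L^k)[[s]].
\end{align*}
By uniqueness, $\varphi$ is multiplicative. By \eqref{pair} and the residue theorem,
\begin{align*}
\chi(a^{(j)})=\wht\chi\bk{-\sigma_{a,j}}=\varphi(a)|_{y_j}.
\end{align*}
So the $j$-th $X$-component of $\chi$ is $\varphi|_{y_j}$.

Step 4. Let $U\subset C^\circ$ be a connected affine open set on which $\mc L$ is trivialized. Then $\varphi$ becomes a homomorphism from $R$ to the regular domain $\MO(U_K)[[s]]$. By Prop.~\ref{special}, $\lambda(\varphi)$ belongs to this ring. By \eqref{scale}, these elements glue to
\begin{align*}
\alpha\in H^0(C_K^\circ,\omega_C(\DX))[[s]].
\end{align*}
The expansion of $\alpha$ at $x_i$ is $\lambda(\varphi_i^0)dt$. By Prop.~\ref{special} again, its residue at $y_j$ is $\lambda(\varphi|_{y_j})$. The residues of $\alpha$ add up to zero. Together with \eqref{incoming}, this gives
\begin{align*}
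\sum\nolimits_j\lambda(\varphi|_{y_j})=\sum\nolimits_l\big(\Delta_lp_l\,\delta\xi_l+(\Delta_l-1)\xi_l\,\delta p_l\big),
\end{align*}
which says that $\Lambda_1(\chi,\delta)=0$.
\end{proof}

\subsection{Proof of Thm.~\ref{trunc}}

\begin{proof}[\textbf{Proof of Thm.~\ref{trunc}}]
If each component contains an outgoing point, combine Prop.~\ref{isotropy} with Thm.~\ref{criterion}.

In general, add one outgoing point to each component, obtaining $\fx^+$. Then $T^+=T_{\fx^+}(\Wbb)$ is holonomic, and $T$ is a quotient of it. Let $\phi\in T^*$, and let $Y$ be the vertex operator at a new point. By Thm.~\ref{structure}-(2), $Y(v)_q\phi=0$ for all $v$ and all $q\geq0$. Hence there is a $\Vbb$-module morphism from $\Vbb$ sending $\idt$ to $\phi$ \cite[Sec.~4.7]{LL04}. So $\phi$ is killed by the annihilator $I\subset A$ of $\Vbb(0)$, which has finite codimension.

Thus $T$ is a quotient of the module obtained from $T^+$ by killing $I$ in each new factor. That module is finitely generated over $\mc A$. Its characteristic variety lies in the projection of $\Ch(T^+)\cap(X^M\times F)$ for a finite set $F$, and so it is isotropic.
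\end{proof}

\section{Dual fusion products}\label{ch5}

\subsection{Weakly-admissible modules are lower-bounded}

The bimodule $A$ is cyclic and holonomic over $A\otimes A^{\mathrm{op}}$, since its characteristic variety lies in the diagonal. By Prop.~\ref{alg}, every central element of $A$ is algebraic. Fix a nonzero polynomial $b$ that annihilates the class of the conformal vector. Let $\mc H$ be its set of roots.

\begin{lm}\label{weights}
Let $\Mbb$ be a weakly-admissible $\Vbb^{\times N}$-module.
\begin{enumerate}[label=(\arabic*)]
\item $\prod_{q=0}^{a_i}b(L_i(0)-q)$ kills $\Omega_a(\Mbb)$. So $\Mbb$ is the direct sum of the joint generalized eigenspaces $\Mbb_{[h]}$, where $h\in(\mc H+\Nbb)^N$. In particular, $\Mbb$ is admissible and is a lower-bounded $\Vbb^{\otimes N}$-module.
\item $\Mbb$ is grading-restricted iff $\dim\Omega_0(\Mbb)<+\infty$.
\end{enumerate}
\end{lm}

\begin{proof}
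(1) Consider one factor. By \cite[Prop.~4.5.7]{LL04}, $o_m(u)o_n(v)w$ is a sum of vectors $o_{m+n}(v')w$. So $o_n(v)\Omega_a\subset\Omega_{a-n}$, where $\Omega_{a-n}=0$ if $n>a$. Let $w\in\Omega_a$. By induction on $a$, the vector $\prod_{q=1}^ab(L(0)-q)w$ is killed by every $o_n(v)$ with $n>0$. So it lies in $\Omega_0$ and is killed by $b(L(0))$. The eigenspaces then give an $\Nbb^N$-grading, and \cite[Thm.~A.4]{GZ1} gives the $\Vbb^{\otimes N}$-module structure.

(2) By (1), $\Omega_0(\Mbb)$ lies in finitely many weight spaces. This proves ``$\Rightarrow$''.

For the converse, we claim that a vector $w$ killed by all $o_{i,n}(a)$ with $a\in\Ebb$ and $n>0$ lies in $\Omega_0(\Mbb)$. Fix $i$, and let $U\subset\Vbb$ be spanned by the homogeneous vectors whose lowering modes kill $w$. Suppose that $\Vbb^{\leq k-1}\subset U$. If $u,v\in U$ and $\wt u+\wt v\leq k$, the commutator formula shows that $o_m(u)o_n(v)w=0$ whenever $m+n>0$. So $Y(u)_{-1}v$ and $Y(u)_{-2}v$ lie in $U$. Hence $U$ contains $C_2(\Vbb)\cap\Vbb(k)$ and all monomials of weight $k$ in $\Ebb$. Thus $\Vbb(k)\subset U$, which proves the claim.

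By the claim, $\Mbb_{[h]}/(\Mbb_{[h]}\cap\Omega_0)$ embeds in a finite direct sum of lower weight spaces. Induction on the weight proves ``$\Leftarrow$''.
\end{proof}

Let $\Mbb'=\bigoplus_h\Mbb_{[h]}^*$ be the contragredient module. Then $\Omega_0(\Mbb')=\hd(\Mbb)^*$, and $\hd(\Mbb)$ has only finitely many weights. The transpose of $o_0(v)$ is $o_0(v^\dagger)$, where $v^\dagger=e^{L(1)}(-1)^{L(0)}v$. The map $\dagger$ induces a filtered anti-automorphism of $A$, which acts on $X$ as $-1\in\Cbb^\times$. So converting between left and right modules by $\dagger$ does not change characteristic varieties.

\begin{pp}\label{serre}
The following hold for lower-bounded $\Vbb^{\otimes N}$-modules.
\begin{enumerate}[label=(\arabic*)]
\item A module is grading-restricted iff its head is finite-dimensional. So grading-restricted modules are holonomic, and the converse holds if $\Vbb$ is $C_2$-cofinite.
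\item A holonomic module has a finite filtration whose quotients satisfy the hypothesis of Thm.~\ref{trunc}, with $w_0$ homogeneous. In particular, it is finitely generated.
\item Submodules, quotients, and extensions of holonomic modules are holonomic.
\end{enumerate}
\end{pp}

\begin{proof}
(1) Apply Lem.~\ref{weights}-(2) to the contragredient module. If $\Vbb$ is $C_2$-cofinite, then $\dim A<+\infty$.

(2) Let $\Wbb\neq0$ be holonomic. Choose a nonzero $\Wbb_{[h]}$ whose total weight has minimal real part. It lies in $\Omega_0(\Wbb)$ and maps isomorphically onto $\hd(\Wbb)_{[h]}$. So it is a holonomic $A^{\otimes N}$-module. A finite set of generators gives a filtration of the required type on the submodule it generates. The head of the quotient has fewer weights, and we conclude by induction.

(3) The functor $\hd$ is right exact, which settles quotients and extensions. For a submodule $\Mbb\subset\Wbb$, we may assume by (2) that $\Wbb$ is generated by a homogeneous $w_0$ as in Thm.~\ref{trunc}. The algebra $\mc S=\gr\Wbb$ of Sec.~\ref{gen} is generated by the symbols of $o_{i,-n}(a)$, where $a\in\Ebb$ and $n\geq0$. So each $\gr\Wbb_{[h]}$ is a finitely generated module over $\gr(A^{\otimes N}w_0)$. With the induced filtration, $\gr\hd(\Mbb)_{[h]}$ is a subquotient of it. Hence $\hd(\Mbb)$ is holonomic.
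\end{proof}

\subsection{$\bbs_\fx(\Wbb)$ is the contragredient of a holonomic module}

\begin{thm}\label{dual}
Let $\Wbb$ be a holonomic $\Vbb^{\otimes N}$-module. Then $\bbs_\fx(\Wbb)=\Tbb'$ for a holonomic $\Vbb^{\otimes M}$-module $\Tbb=\boxtimes_\fx(\Wbb)$ whose head is $T_\fx(\Wbb)$.
\end{thm}

\begin{proof}
Since $T_\fx$ is right exact, $T_\fx(\Wbb)$ is holonomic by Prop.~\ref{serre}-(2) and Thm.~\ref{trunc}.

Put $\Bbbb=\bbs_\fx(\Wbb)$. It is lower-bounded by Thm.~\ref{structure} and Lem.~\ref{weights}. Let $\Tbb_{[h]}$ be the image of the evaluation map $\Wbb\rightarrow\Bbbb_{[h]}^*$, and let $\Tbb=\bigoplus_h\Tbb_{[h]}\subset\Bbbb'$. Each $\Bbbb_{[h]}$ lies in some $\Omega_a(\Bbbb)=\ST_{\fx,a}(\Wbb)^*$, on which every mode is the transpose of an operator on $\Wbb$. So $\Tbb$ is a submodule of $\Bbbb'$.

By Lem.~\ref{weights}, the projection of $\ST_{\fx,a}(\Wbb)^*$ onto a weight space is a polynomial in the $L_j(0)$. It is therefore the transpose of a projection of $\ST_{\fx,a}(\Wbb)$. For large $a$ this shows that $\Bbbb_{[h]}=\Tbb_{[h]}^*$, so $\Bbbb=\Tbb'$. For $a=0$ it shows that the image of the injection $\hd(\Tbb)\rightarrow\Omega_0(\Bbbb)^*$ is $T_\fx(\Wbb)$. The two module structures correspond under $\dagger$. Hence $\Tbb$ is holonomic.
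\end{proof}

\subsection{Proofs of Thm.~\ref{main2} and Prop.~\ref{sharp}}

By \cite[App.~B]{GZ1}, $T_\fq(\Vbb)$ is the regular bimodule $A$, with the left action converted to a right action by $\dagger$.

\begin{proof}[\textbf{Proof of Thm.~\ref{main2}}]
(c)$\Rightarrow$(a): Let $I$ be the smallest ideal of finite codimension. Let $\Ybb$ be the sum of all grading-restricted submodules of $\bbs_\fx(\Wbb)$. Then $\Omega_0(\Ybb)$ is a union of finite-dimensional $A^{\otimes M}$-modules, so it is killed by $I$ in each factor. It is thus contained in the dual of $T_\fx(\Wbb)\otimes_{A^{\otimes M}}(A/I)^{\otimes M}$, which is finite-dimensional by Thm.~\ref{dual}. By Lem.~\ref{weights}, $\Ybb$ is grading-restricted. Every morphism from a grading-restricted module to $\bbs_\fx(\Wbb)$ has image in $\Ybb$. So (a) follows from Thm.~\ref{structure}-(3).

(a)$\Rightarrow$(b): This is a special case.

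(b)$\Rightarrow$(c): Let $\Ybb_0$ be the image in $\bbs_\fq(\Vbb)$ of the module provided by (b). By the two universal properties, $\Ybb_0$ contains every grading-restricted submodule. Let $I$ be an ideal of finite codimension. The subspace $(A/I)^*$ of $A^*=\Omega_0(\bbs_\fq(\Vbb))$ generates a submodule with finite-dimensional head, which is grading-restricted by Prop.~\ref{serre}. So $\dim A/I\leq\dim\Omega_0(\Ybb_0)<+\infty$. An ideal of maximal finite codimension is then the smallest one.

It remains to verify (c) in the three cases.

(1) The center of $U(\fk g,f)$ is finitely generated, and its image in $A$ consists of algebraic elements. So this image is finite-dimensional. Hence the bimodule $A$ has a finite filtration by quotients of central reductions of $U(\fk g,f)$. These reductions are global sections of quantized conical symplectic resolutions, so they have finite length as bimodules by \cite[Thm.~1.3]{Los17}. Thus the ideals of $A$ satisfy the descending chain condition.

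(2) By \cite[Thm.~1.4]{ES10}, $A$ has only finitely many finite-dimensional simple modules. So the eigenvalues of $[h]$ on finite-dimensional modules lie in a fixed finite set. The commutator with $[h]$ is induced by $Y(h)_0$. Its eigenvectors whose eigenvalues are large in absolute value therefore kill every finite-dimensional module. The ideal $I$ they generate lies in every ideal of finite codimension. On the other hand, $\gr I$ contains a power of each eigenvector in $\gr A$ with nonzero eigenvalue. So $\mathrm V(\gr I)$ consists of fixed points, and $\dim A/I<+\infty$.

(3) Take the intersection of the annihilators of the finitely many finite-dimensional simple modules.
\end{proof}

\begin{proof}[\textbf{Proof of Prop.~\ref{sharp}}]
The characteristic variety of $T_\fq(\Vbb)=A$ projects onto the Poisson subvariety $\Specm\gr A$ of $X$. So $A$ is leaf-finite. By Prop.~\ref{alg}, applied to the regular bimodule, the class of the conformal vector is algebraic in $A$. For a simple, finitely strongly generated VOA of CFT type, this implies $\Specm\gr A=X$ by \cite[Thm.~1]{DGRZ26}. Hence $X$ has finitely many leaves.
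\end{proof}

\end{document}
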